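\documentclass[11pt, reqno]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}

\title{Universality of self-similar blowup for large wave maps in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The wave maps equation from $(1+3)$-dimensional Minkowski space into the $3$-sphere has an explicit self-similar solution, which is conjectured to describe the blowup of generic large data. We prove that it describes the blowup of large classes of data that are not close to it. First, a corotational singularity has this profile if and only if, near the tip of its backward lightcone, the polar angle stays in a fixed neighborhood of $[0,\frac\pi2]$. Second, we find an explicit invariant region of the flow in which this condition holds. As a consequence, every corotational map blows up with the explicit profile if it is given a sufficiently large multiple of any velocity field that has a nondegenerate zero at the origin. A version of this statement holds without symmetry. The proofs rest on a maximum principle at the level of third derivatives.
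\end{abstract}

\maketitle

\section{Introduction}
\noindent A wave map from Minkowski space $\R^{1,3}$ into the sphere $\S^3\subseteq\R^4$ is a solution of
\begin{align}\label{wm}
    \pd^\mu\pd_\mu U+(\pd^\mu U\cdot\pd_\mu U)U=0.
\end{align}
The equation is invariant under dilations, and its conserved energy scales like a length. Hence the problem is energy supercritical. For corotational maps
\[
U(t,x)=\begin{pmatrix}\sin(u(t,|x|))\frac{x}{|x|}\\ \cos(u(t,|x|))\end{pmatrix},
\]
Eq.~\eqref{wm} reduces to
\begin{align}\label{corot}
    \pd_t^2u-\pd_r^2u-\frac2r\pd_ru+\frac{\sin(2u)}{r^2}=0.
\end{align}
We always take data $(u,\pd_tu)|_{t=0}$ that are smooth and odd in $r$. Finite time blowup is exhibited by the solution of Shatah \cite{Sha88} and Turok and Spergel \cite{TS90},
\[
    u_*^T(t,r)=2\arctan\Big(\frac{r}{T-t}\Big).
\]
We denote the corresponding map by $U_*^T$.

\begin{defin}
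A solution $u$ of Eq.~\eqref{corot} \emph{blows up with profile $u_*$} if its maximal time of existence $T$ is finite and $U(T+\lambda t,\lambda x)\to U_*^0(t,x)$ in $C^\infty_{\mathrm{loc}}((-\infty,0)\times\R^3)$ as $\lambda\searrow0$.
\end{defin}

On the basis of numerical experiments, Bizo\'n, Chmaj, and Tabor \cite{BCT00} conjectured that sufficiently large data blow up, and that they generically do so with profile $\pm u_*$. The rigorous theory shows that $U_*^T$ attracts the data in a small neighborhood of its own. The conjecture, however, concerns data that bear no resemblance to $U_*^T$. In the present paper we treat such data.

\begin{thm}\label{large}
Let $u_0,u_1$ be arbitrary smooth odd functions with $u_1'(0)>0$. Then, for all sufficiently large $\kappa$, the solution of Eq.~\eqref{corot} with data $(u_0,\kappa u_1)$ blows up with profile $u_*$. Its blowup time satisfies $T\sqrt{\kappa u_1'(0)}\to T_0$ as $\kappa\to\infty$, where $T_0$ is an absolute constant.
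\end{thm}

If $u_1'(0)<0$, one obtains the profile $-u_*$. There is no restriction on the size or the degree of $u_0$. The result extends to maps without symmetry as follows.

\begin{thm}\label{nosym}
There exists $\delta_0>0$ with the following property. Let $U_0:\R^3\to\S^3$ and $U_1:\R^3\to\R^4$ be smooth with $U_0\cdot U_1=0$. Assume that $U_1(x_0)=0$ and that the singular values of $DU_1(x_0)$ lie in $[\sigma,(1+\delta_0)\sigma]$ for some $\sigma>0$. Then, for all sufficiently large $\kappa$, there is a point $(T,X)$ with $T+|X-x_0|\lesssim(\kappa\sigma)^{-1/2}$ such that the solution of Eq.~\eqref{wm} with data $(U_0,\kappa U_1)$ exists in the backward lightcone of $(T,X)$ and
\begin{align}\label{conv}
    \lim_{t\nearrow T}\ \sup_{|x-X|\leq T-t}\Big(|U-\widetilde U|+(T-t)|\pd U-\pd\widetilde U|\Big)=0.
\end{align}
Here $\widetilde U$ blows up at $(T,X)$ and is obtained from $U_*^0$ by a Poincar\'e transformation and an isometry of $\S^3$.
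\end{thm}

The proofs combine two nonperturbative results. The first one characterizes the profile $u_*$ among all corotational singularities by the range of the solution alone. We write
\[
\mathcal C_T:=\{(t,r):0\leq t<T,\ 0\leq r\leq T-t\}.
\]

\begin{thm}\label{char}
There exists $\eps_0>0$ with the following property. A solution of Eq.~\eqref{corot} with finite maximal time of existence $T$ blows up with profile $u_*$ if and only if
\[
-\eps_0\leq u\leq\frac\pi2+\eps_0\quad\text{in $\mathcal C_T$ near }(T,0).
\]
\end{thm}

No bound on derivatives and no blowup rate is assumed. In particular, this range admits neither discretely self-similar blowup nor blowup by concentration of a harmonic map. The second result is Theorem~\ref{invariant} below. It gives explicit differential inequalities on the data that force blowup and keep $u$ in $[0,\frac\pi2]$ throughout $\mathcal C_T$.

We do not prove the full conjecture of \cite{BCT00}. We do not show that all other singularities are nongeneric, and Theorem~\ref{large} does not cover large data at rest.

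The argument proceeds in the following steps.
\begin{itemize}
\item In three dimensions, the outgoing null derivative of $ru$ is monotone along ingoing rays as long as $0\leq u\leq\frac\pi2$. Its value on the backward lightcone therefore serves as a Lyapunov function. We show that the trace on the lightcone determines the asymptotics away from the axis, and we exclude the equator map as a limit. This gives Theorem~\ref{char}.
\item The family $u_*^T$ is described by two first order equations that do not contain $T$. For an \emph{arbitrary} solution, the defects in these equations satisfy a homogeneous linear system. This system does not preserve signs. However, after two further differentiations, a suitable quadratic expression does.
\item After rescaling, the data in Theorem~\ref{large} converge to $(0,r)$. We show by hand that this single solution enters the invariant region. The known stability of $U_*^T$ then transfers the conclusion to large finite $\kappa$.
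\end{itemize}

\subsection{Related results}
The stability of $u_*^T$ under small corotational perturbations was proved in \cite{Don11,DSA12,CDX16}. It was extended to higher dimensions in \cite{CosDG17,ChaDG17}, to the whole space in \cite{Glo25}, and to critical regularity in \cite{DW25}. Without symmetry, mode stability is due to Weissenbacher, Koch, and Donninger \cite{WKD25} in three dimensions and to Donninger and Moscatelli \cite{DM26a} in higher dimensions. Nonlinear stability was deduced in \cite{DM26b}. For the region outside the backward lightcone, see \cite{KK26}. All of these results are perturbative. We use them only in the form recalled in Appendix~\ref{prelim}.

Evidence for universality comes from the simulations in \cite{BCT00,LHI00,BB15}. Some hypothesis on the data is necessary, since Bizo\'n \cite{Biz00} constructed infinitely many further self-similar solutions. These cross the equator inside the lightcone. For general large data, Dodson and Lawrie \cite{DL15} proved that a bounded critical norm excludes blowup. General results on blowup profiles of wave equations have mostly relied on a coercive energy, as for critical wave maps \cite{Str03} or for the one-dimensional semilinear equation \cite{MZ07}. To our knowledge, the blowup profile of a supercritical wave map has not been determined before for data far from a self-similar or static solution. In dimensions $d\geq7$, blowup by concentration of a harmonic map does occur \cite{GIN18}.

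Several ingredients have precedents. The system \eqref{PM} is a nonlinear counterpart of the supersymmetric removal of the symmetry mode in \cite{CosDG17,DM26a}. The quantity $A$ below is the dipole version of the conserved quantities of Newman and Penrose \cite{NP68}. Lemma~\ref{cone} is a red-shift estimate in the sense of \cite{DR09}, and Lemma~\ref{equator} uses Kaplan's test function method \cite{Kap63}. Invariant regions are a classical tool for parabolic systems \cite{CCS77}.

\subsection{Null formulation}
Set $g(u):=2u-\sin(2u)$. The function $\varphi=u/r$ is a radial solution of
\begin{align}\label{5d}
(\pd_t^2-\Delta)\varphi=r^{-3}g(r\varphi)\quad\text{on }\R^{1,5},
\end{align}
and the right-hand side is a smooth function of $r^2$ and $\varphi$. Away from the axis $r=0$, Eq.~\eqref{corot} is a one-dimensional wave equation with a globally Lipschitz nonlinearity. Standard local theory thus shows that a solution with maximal time of existence $T$ is smooth on $\{0\leq t<T+r\}$. If $T<\infty$, then $u/r$ is unbounded near $(T,0)$ in $\{t<T\}$.

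We call the lines $t-r=\mathrm{const}$ \emph{outgoing rays} and the lines $t+r=\mathrm{const}$ \emph{ingoing rays}. The operators
\[
D_\pm:=r(\pd_t\pm\pd_r)
\]
act as $\pm\frac{d}{d\log r}$ along these rays and satisfy $(D_-+1)D_+=(D_+-1)D_-$. We write
\[
p:=D_+u,\quad q:=D_+^2u,\quad j:=D_+^3u,\quad b:=D_-u.
\]
Then Eq.~\eqref{corot} is equivalent to either of
\begin{align}\label{pb}
D_-p=-b-\sin(2u),\qquad D_+b=p-\sin(2u).
\end{align}
We also use
\[
\psi:=u+p,\quad A:=(D_++2)\psi=q+3p+2u,\quad B:=(D_+-1)A=j+2q-p-2u.
\]
The commutation relation yields
\begin{align}
D_-\psi&=-\sin(2u),\label{psi}\\
(D_-+1)D_+\psi&=\sin(2u)-2\cos(2u)p,\label{Dpsi}\\
(D_-+1)A&=g(u)+g'(u)p,\label{A}\\
(D_-+2)B&=g'(u)(q-p)+g''(u)p^2-2g(u).\label{B}
\end{align}
Along an outgoing ray that starts on the axis we have
\begin{align}\label{out}
u=\frac1r\int_0^r\psi\,dr',\qquad\psi=\frac1{r^2}\int_0^rr'A\,dr'.
\end{align}
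Along an ingoing ray, an equation $(D_-+1)Y=Z$ integrates to
\begin{align}\label{in}
Y(r)=\frac r{r_0}Y(r_0)+r\int_r^{r_0}Z\,\frac{dr'}{r'^2}.
\end{align}

\subsection{Similarity coordinates}
Around a point $(T,0)$ we use the coordinates
\[
\tau=-\log(T-t+r),\qquad\xi=\frac{T-t-r}{T-t+r}.
\]
The axis is $\xi=1$, the backward lightcone is $\xi=0$, and the slice $t=T$ is $\xi=-1$. We have $r=\frac12e^{-\tau}(1-\xi)$, $D_+=-(1-\xi)\pd_\xi$, and $D_-=(1-\xi)(\pd_\tau+\xi\pd_\xi)$. Hence Eq.~\eqref{corot} becomes
\begin{align}\label{sim}
(\pd_\tau+\xi\pd_\xi)\psi=-\frac{\sin(2u)}{1-\xi},\qquad\psi=-\pd_\xi\big[(1-\xi)u\big].
\end{align}
By a \emph{weak solution} we mean a continuous $u$ for which $\psi$ is locally Lipschitz in $r>0$ and the first equation in \eqref{sim} holds along every ingoing ray. It is \emph{self-similar} if it does not depend on $\tau$. On the lightcone, $u_*^T$ has the values $u=\frac\pi2$ and $\psi=\psi_*:=\frac\pi2+2$.

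\section{Characterization of the blowup profile}

\subsection{A priori bounds}
We will use the following elementary fact twice. Suppose that a locally bounded function $n\geq0$ satisfies
\begin{align}\label{iter}
n(\tau)\leq e^{\tau_1-\tau}n(\tau_1)+\frac12\sup_{[\tau_1,\tau]}n+a\quad\text{for all }\tau\geq\tau_1\geq\tau_0.
\end{align}
Then $n$ is bounded. Letting first $\tau$ and then $\tau_1$ tend to infinity gives $\limsup_{\tau\to\infty}n(\tau)\leq2a$.

\begin{lem}\label{apriori}
There is an absolute constant $C_0$ such that $|u|\leq2$ in $\mathcal C_T$ near $(T,0)$ implies $|\psi|+|D_+\psi|\leq C_0$ in $\mathcal C_T$ near $(T,0)$.
\end{lem}
\begin{proof}
Let $n(\tau):=\sup_{0\leq\xi\leq1}|D_+\psi|$. For fixed $\tau$, the variable $\log r$ ranges over a half-line, so Landau's inequality gives $\sup|p|^2\leq4\sup|u|\sup|q|$. Since $q=D_+\psi-p$, we obtain $\sup|p|\leq\frac14n(\tau)+C$. The right-hand side of Eq.~\eqref{Dpsi} is therefore bounded by $\frac12n+C$. Along an ingoing ray in $\mathcal C_T$ we have $r(\tau)\leq e^{\tau_1-\tau}r(\tau_1)$. Thus \eqref{in} yields \eqref{iter} with an absolute constant $a$.
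\end{proof}

The next lemma shows that a solution of small amplitude does not concentrate.

\begin{lem}\label{small}
Let $0\leq t_0<t-r<T$ and $\mathcal J:=\{(t',r'):t_0\leq t'-r'\leq t-r,\ t'+r'\leq t+r\}$. Assume that $|u|\leq\frac14$ on $\mathcal J$ and that $|A|\leq K$ on $\mathcal J\cap\{t'-r'=t_0\}$. Then
\[
|u(t,r)|\leq C_K\frac{r}{t+r-t_0}.
\]
\end{lem}
\begin{proof}
The weight $\omega:=r'/(t'+r'-t_0)$ equals $\frac12$ for $t'-r'=t_0$. It is proportional to $r'$ along ingoing rays and nondecreasing along outgoing rays. By smoothness, $K_1:=\sup_{\mathcal J}\omega^{-1/2}|A|$ is finite. From \eqref{out} we get $|u|,|\psi|\leq\frac12K_1\omega^{1/2}$. Since $0\leq g(u)/u\leq g'(u)\leq4u^2$,
\[
|g(u)+g'(u)p|\leq4u^2(|\psi|+|u|)\leq4u^2K_1\omega^{1/2}.
\]
Now Eqs.~\eqref{A} and \eqref{in} give
\[
|A|\leq2K\omega+\omega\int_\omega^{1/2}4u^2K_1\omega'^{-3/2}\,d\omega'.
\]
Inserting $|u|\leq\frac14$, we find $K_1\leq\sqrt2K+\frac12K_1$. Inserting $4u^2\leq K_1^2\omega'$ instead, we find $|A|\leq C_K\omega$. The claim follows from \eqref{out}.
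\end{proof}

\subsection{Control by the lightcone}

\begin{lem}\label{cone}
Let $I\subseteq(-\infty,1)$ be a compact interval containing $0$. Let $u$ be a weak solution on $[\tau_0,\infty)\times I$ and let $f$ be a self-similar weak solution on $I$. Set $E:=|u-f|+|\psi-\psi_f|$. Then
\[
\limsup_{\tau\to\infty}\ \sup_{\xi\in I}E(\tau,\xi)\leq C_{f,I}\limsup_{\tau\to\infty}E(\tau,0).
\]
\end{lem}
\begin{proof}
Suppose that $E(\tau,0)\leq\eps$ for large $\tau$. For $K>0$ we define
\[
\zeta(\tau,\xi):=e^{-K|\xi|}\,\frac{(\psi-\psi_f)(\tau,\xi)-(\psi-\psi_f)(\tau,0)}{\xi},\qquad n(\tau):=\sup_{I\setminus\{0\}}|\zeta(\tau,\cdot)|.
\]
The second equation in \eqref{sim} gives $E\leq C(\eps+|\xi|e^{K|\xi|}n)$. It also shows that the $\xi$-derivative of $(\sin(2u)-\sin(2f))/(1-\xi)$ is bounded by $CE$. Hence the first equation in \eqref{sim} implies
\[
\big|(\pd_\tau+\xi\pd_\xi+1+K|\xi|)\zeta\big|\leq C_1(\eps+|\xi|n),
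\]
where $C_1$ does not depend on $K$. For $K=2C_1$, the right-hand side is at most $(1+K|\xi|)(\frac12n+C_1\eps)$. Followed backwards in time, the characteristics approach $\xi=0$ and stay in $I$. Integration along them yields \eqref{iter} with $a=C_1\eps$.
\end{proof}

\subsection{Nonlinear factorization}
From now on we abbreviate
\[
s:=\sin u,\quad c:=\cos u,\quad y:=1-\cos u,\quad p_*(u):=y+s,\quad b_*(u):=y-s.
\]
Every $u_*^T$ satisfies $r\pd_ru=s$ and $r\pd_tu=y$, that is, $p=p_*(u)$ and $b=b_*(u)$. For a general solution we define
\[
P:=p-p_*(u),\qquad M:=b-b_*(u).
\]
Since $(1+p_*')b_*=-\sin(2u)$ and $(1-b_*')p_*=\sin(2u)$, Eq.~\eqref{pb} turns into
\begin{align}\label{PM}
D_-P=-(1+c+s)M,\qquad D_+M=(1+c-s)P.
\end{align}

\begin{lem}\label{zoom}
Let $u$ be a weak solution on $\R\times[0,1)$ with $0\leq u\leq\frac\pi2$ and $|\psi|+|D_+\psi|\leq C_0$. Then, as $\tau\to\infty$, $u$ converges to one of the solutions $0$, $\frac\pi2$, $u_*^T$. The convergence is locally uniform in $\xi\in[0,1)$ and also holds for $\psi$.
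\end{lem}
\begin{proof}
Since $u$ is bounded, it is the mean value of $\psi$ over $[\xi,1]$. Together with $|\pd_\tau\psi|\leq C/(1-\xi)$, this shows that $u(\cdot,0)$ is uniformly continuous. On the lightcone we have $\pd_\tau\psi=-\sin(2u)\leq0$. Hence $\psi(\tau,0)$ converges, $\sin(2u(\cdot,0))$ is integrable, and $u(\tau,0)$ tends to $0$ or $\frac\pi2$.

There is a self-similar weak solution $f$ on $[0,1)$ that takes these limiting values at $\xi=0$. Indeed, because $\sin(2f(0))=0$, the system
\[
\psi_f(\xi)=\psi_f(0)-\int_0^\xi\frac{\sin(2f)}{\xi'(1-\xi')}\,d\xi',\qquad(1-\xi)f(\xi)=f(0)-\int_0^\xi\psi_f\,d\xi'
\]
can be solved near $0$ by contraction, and the solution extends to $[0,1)$. By Lemma~\ref{cone}, $(u,\psi)$ converges to $(f,\psi_f)$. In particular, $0\leq f\leq\frac\pi2$ and $\psi_f$ is bounded.

It remains to identify $f$. The function $\psi_f$ is nonincreasing, and so is its mean value $f$. Both have the same limit $f(1)$ as $\xi\to1$, and the convergence of the first integral forces $\sin(2f(1))=0$. If $f$ is not constant, we therefore have $f(0)=\frac\pi2$ and $f(1)=0$. On self-similar solutions, $D_-=-\xi D_+$. Thus Eq.~\eqref{PM} gives
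\[
D_+(PM)=\frac{1+c+s}{\xi}M^2+(1+c-s)P^2\geq0.
\]
At $\xi=1$ both $P$ and $M$ vanish. At $\xi=0$ we have $M=-\xi p-b_*(\frac\pi2)=0$. Hence $M\equiv0$, and then $P\equiv0$ by \eqref{PM}. The resulting identity $b_*(f)=-\xi p_*(f)$ says that $\tan\frac f2=\frac{1-\xi}{1+\xi}=\frac r{T-t}$.
\end{proof}

\subsection{Exclusion of the equator map}
We call a sequence of smooth solutions $u_n$ \emph{admissible} if
\begin{align}\label{adm}
-\eps_n\leq u_n\leq\frac\pi2+\eps_n,\quad|\psi_n|+|D_+\psi_n|\leq C_0\quad\text{on }\{t\geq-1/\eps_n,\ t+r\leq0,\ r>0\}
\end{align}
for some $\eps_n\to0$. The solutions may be singular at $(0,0)$. By Eq.~\eqref{psi}, the functions $\psi_n$ are locally uniformly Lipschitz in $r>0$. In view of \eqref{out}, a subsequence of $(u_n,\psi_n)$ converges locally uniformly on $\{t+r\leq0,\ r>0\}$. The limit is a weak solution as in Lemma~\ref{zoom}, with $T=0$.

\begin{lem}\label{equator}
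No admissible sequence converges to the constant $\frac\pi2$.
\end{lem}
\begin{proof}
Assume the contrary and let $Z_n:=\{|t+2|\leq1,\ 0\leq r\leq\frac12,\ u_n\leq1\}$. Then $\lambda_n:=\max_{Z_n}r$ tends to $0$. Let $(t_n,r_n)$ maximize $r-\sqrt{\lambda_n}|t+2|$ on $Z_n$. The maximum is positive because $u_n(-2,0)=0$. Hence $r_n>0$ and $|t_n+2|\leq\sqrt{\lambda_n}$. Moreover,
\[
r\leq r_n+\sqrt{\lambda_n}|t-t_n|\quad\text{on }Z_n.
\]
A subsequence of $u_n(t_n+r_nt,r_nr)$ therefore converges on the whole half-plane $r>0$, and the limit satisfies $u(0,1)\leq1$ and $1\leq u\leq\frac\pi2$ for $r\geq1$. For $r\geq1$, the function $w:=r(\frac\pi2-u)\geq0$ then obeys
\[
(\pd_t^2-\pd_r^2)w=\frac{\sin(2u)}{r}\geq\frac w{r^2}
\]
in the sense of distributions. Let $\chi(r):=\sqrt r\sin(\frac12\log r)$ on $[1,e^{2\pi}]$ and $\chi:=0$ elsewhere. Then $\chi''\geq-\frac1{2r^2}\chi$ as measures, and we obtain
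\[
\frac{d^2}{dt^2}\int\chi w\,dr\geq\frac12\int\frac{\chi w}{r^2}\,dr\geq0.
\]
A bounded convex function on $\R$ is constant. Hence $w=0$ for $1\leq r\leq e^{2\pi}$, which contradicts $u(0,1)\leq1$.
\end{proof}

\subsection{Proof of Theorem \ref{char}}
The condition is clearly necessary. Suppose that it is not sufficient for any $\eps_0$. After translations and dilations, Lemma~\ref{apriori} provides solutions $u_n$ that satisfy \eqref{adm} with $\eps_n=\frac1n$ and blow up at $(0,0)$, but not with profile $u_*$.

\emph{Step 1: Behavior along ingoing rays.} For $v_n\in[-1,0]$ and $\lambda_n\in(0,1]$, the sequence $u_n(v_n+\lambda_nt,\lambda_nr)$ is again admissible. Let $u$ be a limit of a subsequence. By a diagonal argument, the limit of $u$ as $\tau\to\infty$ is also the limit of an admissible sequence. By Lemmas~\ref{zoom} and~\ref{equator}, it equals $0$ or $u_*^0$.

Fix $\eta\in(0,\frac18]$ and call a point \emph{good} if $\psi_n$ is within $\eta$ of $0$ or $\psi_*$ there. We claim that there is a $\Lambda$ such that, for large $n$, every segment
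\[
\{t+r=v,\ e^{-\Lambda}\lambda\leq r\leq\lambda\},\qquad v\in[-1,0],\quad\lambda\in(0,1],
\]
contains a good point. Otherwise, we obtain a limit $u$ as above for which $\psi(\tau,0)$ stays away from $0$ and $\psi_*$ as $\tau\to\infty$, which is impossible.

By Eq.~\eqref{psi} we have $D_-\psi_n\leq\frac2n$. For large $n$, the function $\psi_n$ thus increases by at most $\eta$ over two consecutive segments. This has two consequences along these rays.
\begin{itemize}
\item Once $\psi_n\leq\eta$, all later good points are close to $0$, and $|\psi_n|\leq2\eta$ from there on.
\item If all good points are close to $\psi_*$, then $|\psi_n-\psi_*|\leq2\eta$ after the first of them.
\end{itemize}

\emph{Step 2: Away from the axis.} We apply Step 1 to the ray $v=0$. Since $\eta$ is arbitrary, we may pass to a subsequence and find $f\in\{0,u_*^0\}$ with
\[
\lim_{n\to\infty}\limsup_{\tau\to\infty}|\psi_n(\tau,0)-\psi_f(0)|=0.
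\]
The same holds for $|u_n(\tau,0)-f(0)|$. Indeed, a limit of sufficiently late $\tau$-translates of $u_n$ has $\psi\equiv\psi_f(0)$ on the lightcone. So $\sin(2u)=0$ there, $u(\cdot,0)$ is constant, and by Step 1 the constant is $f(0)$. Now Lemma~\ref{cone} gives
\begin{align}\label{close}
\lim_{n\to\infty}\limsup_{\tau\to\infty}\ \sup_I\big(|u_n-f|+|\psi_n-\psi_f|\big)=0
\end{align}
for every compact interval $I\subseteq(-\infty,1)$.

\emph{Step 3: Near the axis.} Take $\eta=\frac18$ and choose $\xi_1\in(0,1)$ with $\psi_f(\xi_1)<\eta$. Let $n$ be large. By \eqref{close}, all late ingoing rays enter the region $\xi\geq\xi_1$ with $\psi_n\leq\eta$. Step 1 and \eqref{out} then show that $|u_n|\leq\frac14$ for $\xi\geq\xi_1$ and large $\tau$.

If $f=0$, this bound extends to $\xi\geq-1$ by \eqref{close}. Lemma~\ref{small} with a fixed $t_0$ shows that $u_n/r$ is bounded near $(0,0)$ in $\{t<0\}$. This is impossible, so $f=u_*^0$.

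Let $r\leq\delta|t|$, where $\delta>0$ is small in terms of $\xi_1$. We apply Lemma~\ref{small} with $t_0=(1+2\delta)t$ and $K=2C_0$. Together with \eqref{close}, this gives $|u_n|\leq Cr/|t|$ for $r\leq3|t|$ and $t$ close to $0$, with $C$ independent of $n$. By Lemma~\ref{higher}, all derivatives of the rescaled maps $U_n(\lambda\,\cdot)$ are eventually bounded near $\{-1\}\times\overline{\B_2}$ as $\lambda\to0$, with bounds independent of $n$. By \eqref{close} and compactness, the data of $U_n(\lambda\,\cdot)$ on this ball are therefore as close to those of $U_*^0$ as we wish, in any Sobolev norm, provided that $n$ is large and $\lambda$ is small. Corollary~\ref{open} shows that $u_n$ blows up with profile $u_*$, a contradiction. \qed

\section{An invariant region}

\subsection{Higher order defects}
The signs of $P$ and $M$ have a simple meaning. The function $\Theta:=t+r\cot\frac u2$ is the blowup time of the member of the family $u_*^T$ that takes the value $u$ at $(t,r)$, and
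\[
D_+\Theta=-\frac ryP,\qquad D_-\Theta=-\frac ryM.
\]
So $P,M\geq0$ says that this estimate of the blowup time never increases. These two inequalities alone are not preserved, because of the minus sign in Eq.~\eqref{PM}. We therefore pass to higher derivatives.

On $u_*^T$ we have $q=q_*(u):=p_*p_*'$ and $j=j_*(u):=p_*q_*'$. Explicitly,
\[
p_*'=c+s,\qquad q_*'=c-s+4sc,\qquad j_*'=6\cos(2u)+(c+s)(12sc-5).
\]
We set $Q:=q-q_*(u)$, $J:=j-j_*(u)$, and $V:=2\cos(2u)$. By definition,
\begin{align}\label{DplusPQ}
D_+P=Q-(c+s)P,\qquad D_+Q=J-q_*'P.
\end{align}
Commuting Eq.~\eqref{pb} with $D_+$ yields
\begin{align*}
D_-q&=b-q-(1+V)p+2\sin(2u),\\
D_-j&=-b-2j-Vq+(2+3V)p+4\sin(2u)p^2-3\sin(2u).
\end{align*}
These equations hold in particular for $u_*^T$. Subtracting the resulting identities in $u$, we find
\begin{align}
D_-Q&=-Q-(1+V)P+(1-q_*')M,\label{DQ}\\
D_-J&=-2J-VQ+(2+3V+16scp_*)P+8scP^2-(1+j_*')M.\label{DJ}
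\end{align}

\subsection{The barrier function}
\begin{defin}
We define
\[
N:=J+kQ+lP-\tfrac16Q^2+\nu PQ+\mu P^2,
\]
where
\[
k:=2-2s+5y,\quad l:=-1-6s+7y,\quad\nu:=\tfrac83s-1,\quad\mu:=-\tfrac32(1-s).
\]
\end{defin}

\begin{rem}
For the equation linearized at $u=0$, the quantities $A/r$ and $B/r^2$ are constant along ingoing rays. Hence the sign of $B-\frac16A^2$ is preserved. On the axis it is the sign of $a'-\frac12a^2$, where $a(t)=\pd_ru(t,0)$, and this expression vanishes for $u_*^T$. At $u=0$ the function $N$ equals $B-\frac16A^2$. The remaining terms are chosen such that the next lemma holds.
\end{rem}

\begin{lem}\label{barrier}
Every smooth solution of Eq.~\eqref{corot} satisfies
\begin{align}
(D_-+2)N&=\alpha_1Q+\alpha_2P+\alpha_3PQ+\alpha_4P^2+M\big(\beta_0+\beta_1Q+\beta_2P+\tfrac83cPQ+\tfrac32cP^2\big),\label{DN}\\
D_+Q&=N-\big(k-\tfrac16Q+\nu P\big)Q+\gamma P+\tfrac32(1-s)P^2.\label{DplusQ}
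\end{align}
The coefficients $\alpha_i$, $\beta_i$, $\gamma$ are smooth functions of $u$. They vanish at $u=0$ and are nonnegative on $[0,\frac\pi2]$.
\end{lem}
\begin{proof}
We use Eqs.~\eqref{PM}, \eqref{DQ}, \eqref{DJ}, and $D_-u=b_*+M$, and collect terms. This gives Eq.~\eqref{DN} with the coefficients in the first column below. The second column follows from $y=1-c$ and $s^2=y(1+c)$.
\begin{alignat*}{2}
\alpha_1&=k+b_*k'-V&&=y(4+3s-3c),\\
\alpha_2&=2+3V+16scp_*-(1+V)k+2l+b_*l'&&=y(4-7s+4s^2-c+8sc),\\
\alpha_3&=\tfrac13(1+V)+\nu+b_*\nu'&&=\tfrac43y(2s-y),\\
\alpha_4&=8sc-(1+V)\nu+2\mu+b_*\mu'&&=\tfrac16s(3-4s)^2+8scy+\tfrac32y(s+c),\\
\beta_0&=-1-j_*'+(1-q_*')k-(1+c+s)l&&=y(6+4s^2+10s-8sc),\\
\beta_1&=k'-\tfrac13(1-q_*')-(1+c+s)\nu&&=\tfrac23y+\tfrac13s(9-4c-8s),\\
\beta_2&=l'+(1-q_*')\nu-2(1+c+s)\mu&&=2y+\tfrac53sy+\tfrac13s(21-s-32sc).
\end{alignat*}
Eq.~\eqref{DplusQ} is the second equation in \eqref{DplusPQ}, with $\gamma=-l-q_*'=3s-2y(3-2s)$.

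Now let $0\leq u\leq\frac\pi2$, so that $0\leq y\leq s^2$. The signs of $\alpha_1$, $\alpha_3$, $\alpha_4$, and $\beta_0$ are evident. For $\alpha_2$, note that $4-7s+4s^2>0$. If $s\geq\frac18$, we have $8sc\geq c$, and if $s\leq\frac18$, we have $4-7s-c>0$. For $\beta_1$ we use $4c+8s\leq\sqrt{80}<9$, and for $\beta_2$ we use $32sc\leq16$. Finally, $\gamma\geq s(3-6s+4s^2)\geq0$.
\end{proof}

\subsection{Invariance}
We can now state the second nonperturbative result. For $\theta=0$, its hypotheses are inequalities on the Cauchy data, where higher time derivatives are computed from Eq.~\eqref{corot}.

\begin{thm}\label{invariant}
Let $u$ be a solution of Eq.~\eqref{corot}, let $\theta\in[0,1]$ and $R>0$, and set $\Sigma:=\{t=\theta r,\ 0\leq r\leq R\}$. Assume that $u(\theta R,R)=\frac\pi2$ and that
\[
u\geq0,\qquad r^{-1}\pd_tu>0,\qquad M,P,Q,N\geq0\qquad\text{on }\Sigma.
\]
Then $u$ blows up with profile $u_*$ at a time $T\leq(1+\theta)R$. These inequalities and the bound $u\leq\frac\pi2$ hold in $\mathcal C_T\cap\{t\geq\theta r\}$.
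\end{thm}
\begin{proof}
For $v<T$ with $v\leq(1+\theta)R$, consider the compact triangle $\mathcal T_v:=\{t\geq\theta r,\ t+r\leq v\}$.

\emph{Step 1.} We claim that $0\leq u\leq\frac\pi2$ on $\mathcal T_v$ implies $M,P,Q,N\geq0$ on $\mathcal T_v$. In this step, constants may depend on the solution and on $v$. Taylor expansion at the axis shows that $u=O(r)$ and that $M,P,Q,N=O(r^2)$. We denote negative parts by a superscript $-$ and set
\[
n(t):=\sup\{r'^{-2}N^-(t',r'):(t',r')\in\mathcal T_v,\ t'\leq t\}.
\]
We have $k-\frac16Q+\nu P=2+O(r)$ and $0\leq\gamma\leq Cr$. Hence Eqs.~\eqref{DplusPQ} and \eqref{DplusQ} give
\[
D_+P^-\leq Q^-,\qquad D_+Q^-\leq N^--(2-Cr)Q^-+CrP^-
\]
almost everywhere on each outgoing ray. Thus $h:=P^-+Q^-$ satisfies $\frac{dh}{dr}\leq rn+Ch$. The ray starts on the axis or on $\Sigma$, where $h=M^-=0$. It follows that $h\leq Cr^2n(t)$, and then $M^-\leq Cr^2n(t)$ by Eq.~\eqref{PM}.

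By Lemma~\ref{barrier}, each term on the right-hand side of Eq.~\eqref{DN} is bounded from below by $-Cr(M^-+P^-+Q^-)$. Consequently,
\[
(\pd_t-\pd_r)(r^{-2}N)=r^{-3}(D_-+2)N\geq-Cn(t).
\]
Every ingoing ray in $\mathcal T_v$ starts on $\Sigma$. Hence $n(t)\leq C\int_0^tn(t')\,dt'$, and $n\equiv0$. This proves the claim.

\emph{Step 2.} We show that the conditions
\begin{align}\label{boot}
r^{-1}\pd_tu>0,\qquad u<\frac\pi2\qquad\text{on }\mathcal T_v
\end{align}
hold for all $v$ under consideration. They hold for small $v$, and they are open in $v$. Suppose that they hold for all smaller values than $v$. Then $\pd_tu\geq0$ and $0\leq u\leq\frac\pi2$ on $\mathcal T_v$, and $u/r>0$ off $\Sigma$. So Step 1 applies. From $2r\pd_tu=P+M+2y\geq2y$ we obtain the first inequality in \eqref{boot}. Furthermore, $D_-u\geq b_*(u)$ and $b_*(\frac\pi2)=0$. If $u=\frac\pi2$ at some point, then $u\geq\frac\pi2$ on the rest of the ingoing ray through that point, by ODE comparison. This is impossible, since the ray ends at a regular point of the axis, where $u=0$. Thus \eqref{boot} holds.

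Since $u(\theta R,R)=\frac\pi2$, we conclude that $T\leq(1+\theta)R$. Letting $v\nearrow T$ gives the stated inequalities, and Theorem~\ref{char} identifies the profile.
\end{proof}

\begin{rem}
If $\theta=1$, then $\Sigma$ is an outgoing ray, and the argument in Step 1 shows that $N\geq0$ implies $M,P,Q\geq0$ as long as $0\leq u\leq\frac\pi2$. The region is then described by a single third order differential inequality, in which $N$ may be arbitrarily large.

For an explicit example with $\theta=0$, take the data $\big(2\arctan r,\frac{2\sigma r}{1+r^2}\big)$ and $R=1$. One computes
\[
M=P=(\sigma-1)y,\qquad Q=(1+2c)P,\qquad J=(4c^2+4c-1)P.
\]
For $\sigma\geq1$ this gives $N\geq(12+6cy-8s-4sc)P-6(1-s)P^2\geq\big(2-\frac89(\sigma-1)\big)P$. Hence Theorem~\ref{invariant} applies for $1\leq\sigma\leq3$. The value $\sigma=1$ corresponds to $u_*^1$.
\end{rem}

\section{Large data}

\subsection{The model solution}
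The data $(0,r)$ violate $N\geq0$ for $r>\sqrt2$. However, the solution enters the invariant region after an initial layer.

\begin{prop}\label{model}
The solution of Eq.~\eqref{corot} with data $(0,r)$ blows up with profile $u_*$ at a time $T_0\leq\frac54\sqrt{2\pi}$.
\end{prop}
\begin{proof}
We verify the hypotheses of Theorem~\ref{invariant} with $\theta=\frac14$. Write $v:=t+r$ and $u=tr+\delta$. Then $\delta=O(t^5r)$ locally, and
\[
p=rv+D_+\delta,\quad q=rv+2r^2+D_+^2\delta,\quad A=6rv+A_\delta,\quad B=12r^2+B_\delta.
\]
Here $A_\delta=(D_++2)(D_++1)\delta$ and $B_\delta=(D_+-1)A_\delta$. These two functions vanish at $t=0$, and they satisfy Eqs.~\eqref{A} and \eqref{B} with unchanged right-hand sides.

\emph{Step 1: The initial layer.} Consider a triangle $\{0\leq4t\leq r,\ v\leq v_1\}$ on which $u\leq\frac\pi2$. Assume for the moment that
\begin{align}\label{layer}
u\geq0,\qquad p\geq0,\qquad q-p\geq u
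\end{align}
there. Since $g''\geq0$ and $ug'-2g=4c(s-uc)\geq0$, the right-hand sides of Eqs.~\eqref{A} and \eqref{B} are nonnegative. Hence $A_\delta,B_\delta\geq0$. Integrating the commuting first order factors along outgoing rays from $t=0$, we get
\[
\delta\geq0,\qquad D_+\delta\geq\delta,\qquad D_+^2\delta\geq\delta.
\]
By Eq.~\eqref{psi}, $\psi$ is at most its initial value $v^2$ on each ingoing ray. This means that
\[
(\pd_t+\pd_r)(r\delta)=(D_++1)\delta\leq t^2,\qquad\text{and so}\qquad\delta\leq\frac{t^3}{3r}.
\]
These bounds imply $u\geq tr$, $p\geq r^2$, and $q-p-u\geq2r^2-tr-t^2\geq r^2$, which improves \eqref{layer}. Since \eqref{layer} holds for small $v_1$, it persists by continuity as long as $u\leq\frac\pi2$.

Next, Eq.~\eqref{pb} gives $D_+(b-u)=-\sin(2u)\geq-2tr-2D_+\delta$. Integration yields
\[
b\geq r(r-t)-\delta\geq\tfrac12r^2.
\]
Hence $u$ increases along ingoing rays, and the value $\frac\pi2$ is first attained on the line $t=\frac r4$, at some radius $R\leq\sqrt{2\pi}$. We also obtain $M\geq b\geq0$ and $r^{-1}\pd_tu=\frac{p+b}{2r^2}\geq\frac12$. Finally, $g+g'p\leq g'\psi\leq4v^2\sin^2u$. So \eqref{in} and the monotonicity of $u$ give
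\[
D_+^2\delta\leq A_\delta\leq4s^2vt.
\]

\emph{Step 2: The line $t=\frac r4$.} Put $w:=tr$. For $r\leq R$, Step 1 shows that
\[
\tfrac{48}{49}u\leq w\leq u,\qquad5w\leq p\leq\tfrac{21}4w,\qquad13w\leq q\leq(13+5s^2)w,\qquad B\geq48w.
\]
Since $1\leq p_*'\leq\sqrt2$, we have $u\leq p_*\leq\sqrt2u$ and $u\leq q_*\leq2u$. Therefore,
\[
3.4\,u\leq P\leq4.25\,u,\qquad0\leq Q\leq(12+5s^2)u.
\]
Moreover,
\[
j_*+2q_*-p_*-2u=p_*(3c+s+4sc-1)-2u\leq\big(\sqrt2(\sqrt{10}+1)-2\big)u\leq4u,
\]
and hence $J+2Q-P\geq B-4u\geq43u$. Now we write
\[
N=(J+2Q-P)+(7y-6s)P-\tfrac32(1-s)P^2+(5y-2s-H)Q,\qquad H:=\big(1-\tfrac83s\big)P+\tfrac16Q.
\]
Here $7y-6s\geq7-\sqrt{85}>-2.22$ and $5y-2s\geq5-\sqrt{29}>-0.39$. Consequently,
\[
N\geq33.5\,u-27.1\,(1-s)u^2-(0.39+H)Q.
\]
The function $H$ is affine in $P$. Evaluating it at the two extreme values of $P$ and using $s^2\leq s$, we find
\[
H\leq u\max\{6.25-10.5s,\ 5.4-8.2s\}.
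\]
We distinguish two cases.
\begin{itemize}
\item $s\geq\frac23$: Here $H\leq0$, $(1-s)u\leq\frac\pi6$, and $Q\leq17u$. Thus $N\geq(33.5-14.2-6.7)u\geq0$.
\item $s\leq\frac23$: Here $u\leq1.1s$. Maximizing the resulting quadratic polynomials in $s$ gives $H\leq1.03$ and $(1-s)u\leq0.275$. Since $Q\leq14.3u$, we obtain $N\geq(33.5-7.5-20.4)u\geq0$.
\end{itemize}
So Theorem~\ref{invariant} applies.
\end{proof}

\subsection{Proof of Theorems \ref{large} and \ref{nosym}}
Let $W$ be the wave map from Proposition~\ref{model}. Its data are the constant map $(0,0,0,1)$ and the velocity $(x,0)$. Fix $t_1<T_0$ so close to $T_0$ that the data of
\[
W\big(t_1+(T_0-t_1)t,(T_0-t_1)x\big)
\]
on $\B_2$ are within $\frac12\delta_*$ of the data of $U_*^1$, in the norm of Theorem~\ref{stab}. The map $W$ is smooth for $t\leq t_1$. By continuous dependence and finite speed of propagation, there is a $\delta_1>0$ with the following property. Any solution whose data are $\delta_1$-close to those of $W$ in $H^{m}\times H^{m-1}(\B_{3T_0})$ exists on $\{t\leq t_1,\ |x|\leq3T_0-t\}$ and satisfies the hypothesis of Theorem~\ref{stab} after the same rescaling.

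Now let $(U_0,U_1)$ be as in Theorem~\ref{nosym}. Since $U_1(x_0)=0$, the range of $DU_1(x_0)$ is orthogonal to $U_0(x_0)$. By the polar decomposition, we may apply an isometry of $\S^3$ and assume that $U_0(x_0)=(0,0,0,1)$ and $DU_1(x_0)x=\sigma(Sx,0)$, where $S$ is symmetric with eigenvalues in $[1,1+\delta_0]$. With $\lambda:=(\kappa\sigma)^{-1/2}$, the map $U(\lambda t,x_0+\lambda x)$ has the data
\[
\big(U_0(x_0+\lambda x),\ (\lambda\sigma)^{-1}U_1(x_0+\lambda x)\big).
\]
As $\kappa\to\infty$, they converge to $((0,0,0,1),(Sx,0))$ in $C^\infty_{\mathrm{loc}}$. For small $\delta_0$ and large $\kappa$, they are thus $\delta_1$-close to the data of $W$. This proves Theorem~\ref{nosym}.

In the situation of Theorem~\ref{large} we have $x_0=0$, $\sigma=u_1'(0)$, and $S=\mathrm{id}$. Corollary~\ref{open} gives blowup with profile $u_*$, and $t_1\leq T/\lambda\leq t_1+2(T_0-t_1)$ for large $\kappa$. Since $t_1$ can be taken arbitrarily close to $T_0$, we obtain $T/\lambda\to T_0$. \qed

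\appendix
\section{Preliminary results}\label{prelim}

\subsection{Higher regularity}
The following standard estimate converts a bound at the self-similar rate into bounds on all derivatives.

\begin{lem}\label{higher}
Let $R\geq1$ and assume that $|u|\leq Kr/(T-t)$ for $r\leq R(T-t)$ and $t$ close to $T$. Then, for every multi-index $\alpha$,
\[
\limsup_{t\nearrow T}\ \sup_{|x|\leq R(T-t)}(T-t)^{|\alpha|}|\pd^\alpha U(t,x)|\leq C_{\alpha,K,R}.
\]
\end{lem}
\begin{proof}
Let $\varphi=u/r$ and $\lambda=T-t$. For $i\geq2$ set
\[
E_i:=\lambda^{i-\frac32}\|\nabla^{i-1}\pd_{t,x}\varphi(t,\cdot)\|_{L^2(\B^5_{R\lambda})}.
\]
The function $\phi:=\lambda\varphi(t,\lambda\,\cdot)$ is bounded by $K$ on $\B^5_R$. Since $R\geq1$, the energy inequality for Eq.~\eqref{5d} and Moser's inequality give
\[
\lambda\frac{d}{dt}E_i\leq-\big(i-\tfrac32\big)E_i+C\|\phi\|_{H^{i-1}(\B^5_R)}\leq-\tfrac14E_i+C,
\]
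where we interpolated between $H^i$ and $L^\infty$ in the last step. The constants depend only on $i,K,R$, and hence so does $\limsup E_i$. Sobolev embedding, Eq.~\eqref{5d}, and interpolation in time now bound all rescaled derivatives of $\varphi$. Finally, $U$ is a smooth function of $x\varphi$.
\end{proof}

\subsection{Stability of the self-similar solution}
The next statement follows from \cite[Theorem 1.1]{DM26b} by Sobolev embedding. The last sentence is the corotational stability theorem of \cite{Don11,DSA12,CDX16}, see also \cite{ChaDG17}.

\begin{thm}\label{stab}
There exist $m\geq3$ and $\delta_*>0$ such that the following holds. Consider smooth data for Eq.~\eqref{wm} on $\overline{\B_2}$ that are $\delta_*$-close to the data of $U_*^1$ in $H^m\times H^{m-1}(\B_2)$. Then there are a point $(T,X)$ with $|T-1|,|X|\leq1$ and a map $\widetilde U$ as in Theorem~\ref{nosym} such that the solution exists in the backward lightcone of $(T,X)$ and satisfies \eqref{conv}. If the data are corotational, then $X=0$ and $\widetilde U=U_*^T$.
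\end{thm}

\begin{cor}\label{open}
A solution of Eq.~\eqref{corot} whose data satisfy the hypothesis of Theorem~\ref{stab} blows up with profile $u_*$.
\end{cor}
\begin{proof}
By \eqref{conv}, we have $|u|\leq Cr/(T-t)$ in $\mathcal C_T$, and $(u,\psi)$ converges on the lightcone to the values of $u_*^T$. Lemma~\ref{cone} extends this convergence to every compact interval of $\xi<1$. Hence Lemma~\ref{higher} applies for every $R$, and the convergence holds in $C^\infty_{\mathrm{loc}}$.
\end{proof}

\end{document}
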